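\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\MB}{M_{\mathrm B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fe}{\mathrm{fe}}
\newcommand{\herm}{\mathrm{h}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title[Morphisms between character varieties]{Closedness and finiteness of morphisms between character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

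\begin{abstract}
Consider a morphism $f:Y\to X$ of smooth complex quasi-projective varieties, the closure $Z$ of its image, and the induced morphism $j_Y$ of $\GL_N$-character varieties. We show that:
\begin{itemize}
\item with no hypothesis on $f$, the restriction of $j_Y$ to any irreducible component of the complex character variety has closed image and equidimensional fibres, and it is finite as soon as one point is isolated in its fibre;
\item $j_Y$ is finite over $\Z$, and in every characteristic, when the image of $\pi_1(Z)$ has finite index in $\pi_1(X)$;
\item all representations of $\pi_1(X)$ of rank $N$ that are trivial on $Y$, over all commutative rings, factor on $Z$ through one finite group.
\end{itemize}
This strengthens theorems of Lasell, Lasell--Ramachandran and Deng--Liu.
\end{abstract}
\maketitle

\section{Main results}

Let $f:Y\to X$ be a morphism of connected smooth complex quasi-projective varieties, and let $Z\subset X$ be the closure of its image. Pulling back representations gives morphisms of character varieties
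\[
j_Y:\MB(X,N)\to\MB(Y,N),\qquad j_Z:\MB(X,N)\to \MB(Z,N).
\]
For projective varieties, Deligne \cite[Proposition 8.2.7]{Del74} showed that a cohomology class of $X$ which vanishes on $Y$ already vanishes on $Z$. Lasell \cite{Las95} and Lasell--Ramachandran \cite{LR96} found non-abelian versions of this fact, and Deng and Liu extended them to quasi-projective varieties. In particular, $j_Y$ is quasi-finite in every characteristic if the image of $\pi_1(Z)$ has finite index in $\pi_1(X)$ \cite[Theorem B]{DL23}.

For $N=1$ the map $j_Y$ is a homomorphism of algebraic groups. It therefore has closed image and equidimensional fibres whatever $f$ is. Our main theorem says that these properties persist in every rank.

\begin{thmx}\label{A}
Let $f:Y\to X$ be any morphism of connected smooth quasi-projective varieties, and let $S$ be an irreducible component of $\MB(X,N)_\C$.
\begin{enumerate}
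\item[(i)] The image $j_Y(S)$ is Zariski closed.
\item[(ii)] Every non-empty fibre of $j_Y|_S$ has pure dimension $\dim S-\dim j_Y(S)$.
\item[(iii)] If some point of $S$ is isolated in its fibre of $j_Y|_S$, then $j_Y|_S$ is a finite morphism.
\end{enumerate}
\end{thmx}

Thus, in characteristic zero, $j_Y$ always has closed image, and it is finite whenever it is quasi-finite. We are not aware of an earlier result of this kind without a hypothesis on fundamental groups, even for projective varieties. The theorem fails for general homomorphisms of groups. For instance, the endomorphism $(a,b)\mapsto(a,b^2)$ of the free group induces a generically finite self-map of its irreducible $\GL_2$-character variety. This map contracts the curve obtained by fixing a general $a$ and letting $b$ run through the conjugates of $\mathrm{diag}(1,-1)$.

We prove Theorem \ref{A} only in characteristic zero. The comparison of $Y$ with $Z$, on the other hand, holds over $\Z$.

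\begin{thmx}\label{B}
Let $k$ be $\Z$ or a field. Every function in $j_Z^*\cO(\MB(Z,N)_k)$ is integral over $j_Y^*\cO(\MB(Y,N)_k)$. Hence $j_Y:\MB(X,N)_k\to\MB(Y,N)_k$ is finite if and only if $j_Z$ is. Both are finite if the image of $\pi_1(Z)$ has finite index in $\pi_1(X)$.
\end{thmx}

This replaces ``quasi-finite'' by ``finite'' in \cite[Theorem B]{DL23} and \cite[Theorem 6.1]{Las95}. Our last result is a uniform version of \cite[Theorem A]{DL23}, which concerns semisimplified representations in one characteristic at a time.

\begin{thmx}\label{C}
For each $N$ there is a finite quotient $\Delta_N$ of $\pi_1(Z)$ with the following property. If $B$ is any commutative ring and $\varrho:\pi_1(X)\to\GL_N(B)$ satisfies $f^*\varrho=1$, then the restriction of $\varrho$ to $\pi_1(Z)$ factors through $\Delta_N$.
\end{thmx}

For a single representation over a field, finiteness of the image of $\pi_1(Z)$ follows from the Shafarevich morphisms of \cite{DY23,DY24,BBT24}. Theorem \ref{C} is a short deduction from that case. Theorem \ref{B} combines the reduction theorem of \cite{CDY22} with a valuative criterion; compare Cotner's work on change of the structure group \cite{Cot24}.

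Theorem \ref{A} needs a different method. Curves in $X$ and in $Y$ give two holomorphic $2$-forms on $S$. By Hodge theory, the eigenvalues of one with respect to the other are real, and so they are constant. This spectral gap lets us compare the energies of a harmonic bundle on the two curves. The background is the hyperk\"ahler geometry of Hitchin \cite{Hit87} and Fujiki \cite{Fuj91}, where the energy is both a K\"ahler potential and the moment map for rotation of the Higgs field; see also Verbitsky \cite{Ver98} on hyperk\"ahler subvarieties. Since the local monodromies vary, we prove directly the parts of this picture that we need.

Section \ref{s:pre} collects the results that we quote. Theorem \ref{A} is proved in Section \ref{s:A}. Theorems \ref{B} and \ref{C} are proved in Section \ref{s:BC}, which is independent of Section \ref{s:A}.

\section{Technical preliminaries}\label{s:pre}

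\subsection{Character varieties}
Let $R_{\rm B}(X,N)_k$ be the affine $k$-scheme of homomorphisms $\pi_1(X)\to\GL_N$. The character variety $\MB(X,N)_k$ is the spectrum of its ring of invariants under conjugation. It is of finite type over $k$ \cite{Ses77}.

Over $\C$ we give it the reduced structure. Its points are the semisimple local systems, and its coordinate ring is generated by traces \cite{Pro76}. Hence a surjection of fundamental groups induces a closed embedding. The direct sum map is finite, since the trace on a summand is a sum of roots of the characteristic polynomial. A subset of a complex affine variety is \emph{bounded} if it is relatively compact in the Euclidean topology. A morphism of affine varieties is finite exactly when preimages of bounded sets are bounded.

\subsection{Two reduction theorems}
In this subsection $X$ is smooth and quasi-projective, and $Z\subset X$ is an irreducible closed subvariety.

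\begin{theorem}[{\cite[Theorem H]{CDY22}, \cite[\S2.1]{DY24}}]\label{t:red}
Let $K$ be a non-archimedean local field and $\varrho:\pi_1(X)\to\GL_N(K)$ a representation. If $\varrho$ has bounded image on the fundamental group of the normalization of $Z$, then it has bounded image on $\pi_1(Z)$.
\end{theorem}

\begin{theorem}[{\cite[Theorem A]{DY24}, \cite[Theorem 1.3]{BBT24}}]\label{t:sha}
Let $f:Y\to X$ be a morphism from a connected smooth variety, with image dense in $Z$. Let $K$ be $\C$ or a field of positive characteristic. If $\varrho:\pi_1(X)\to\GL_N(K)$ satisfies $f^*\varrho=1$, then $\varrho(\pi_1(Z))$ is finite.
\end{theorem}

For $K=\C$, the cited theorem says that $\varrho$ is pulled back along a morphism to a Deligne--Mumford stack that contracts $Y$. Then $Z$ maps into the residual gerbe of a point, whose group is finite.

\subsection{Harmonic bundles}
Let $(V,D)$ be a flat bundle with a Hermitian metric $h$, and let $\dagger$ denote the adjoint. Write $D=\nabla+\Psi$ with $\nabla$ unitary and $\Psi=\theta+\theta^\dagger$, where $\theta$ has type $(1,0)$. Put
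\[
D_s=\nabla+e^{-is}\theta+e^{is}\theta^\dagger .
\]
We call $(V,D,h)$ a \emph{harmonic bundle} if $D_s$ is flat for all $s\in\C$. For real $s$, $(V,D_s,h)$ is then a harmonic bundle with Higgs field $e^{-is}\theta$. A harmonic bundle is \emph{tame} if the coefficients of the characteristic polynomial of $\theta$ have logarithmic poles at infinity. It is \emph{pure imaginary} if moreover the residues of the eigenvalues of $\theta$ lie in $i\R$.

\begin{theorem}[{\cite[Part 5]{Moc07}}]\label{t:moc}
A flat bundle on a smooth quasi-projective variety is semisimple if and only if some metric makes it a pure imaginary harmonic bundle. The metric is unique up to flat automorphisms. Pure imaginary harmonic bundles are stable under pull-back by morphisms.
\end{theorem}

On a curve, $D_s=\nabla+\cos s\,\Psi+\sin s\,{*\Psi}$, and harmonicity means $\nabla{*\Psi}=0$. Equivalently, $h$ is an equivariant harmonic map to $\GL_n(\C)/\mathrm U_n$. Its energy density is a constant multiple of $|\Psi|^2$.

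\begin{theorem}[{\cite{Sim90}; for (iii) see also \cite[Proposition 2.1]{Moc16}}]\label{t:sim}
Let $(V,D,h)$ be a tame harmonic bundle of rank $n$ on a curve.
\begin{enumerate}
\item[(i)] The growth of flat sections at the punctures defines a filtered local system. It is a direct sum of stable filtered local systems of degree zero, the degree being the sum of all weights. It determines $(V,D,h)$ up to isomorphism.
\item[(ii)] Suppose that $(V,D,h)$ is pure imaginary, with local monodromy eigenvalues $\mu_1,\dots,\mu_n$ at a puncture. Then the residues of the eigenvalues of $\theta$ have moduli $|\log|\mu_j||/4\pi$. For real $s$, the weights of $(V,D_s,h)$, paired with the monodromy eigenvalues on the corresponding graded pieces, are
\[
\bigl(\kappa\sin s\,\log|\mu_j|,\ \mu_j|\mu_j|^{\cos s-1}\bigr),
\]
where $\kappa$ is a universal constant. In particular, on sectors at the puncture $z=0$, the $D$-flat sections of $V$ and $V^*$ are $O(|z|^{-\epsilon})$ for all $\epsilon>0$.
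\item[(iii)] If the eigenvalues of $\theta$ are bounded by $\Lambda$ on a Euclidean disc of radius $R$, then $|\theta|\le c_n(\Lambda+R^{-1})$ at its centre.
\end{enumerate}
\end{theorem}

\section{Proof of Theorem \ref{A}}\label{s:A}

Throughout this section $C$ is a smooth curve with finitely many connected components. A rank, at most $n$, is fixed on each component, and $M(C)$ is the product of the corresponding complex character varieties. Topological terms refer to the Euclidean topology unless we say ``Zariski''.

\subsection{Estimates on curves}
Choose coordinates $z$ at the punctures, and a conformal metric equal to $|dz/z|^2$ on the \emph{ends} $\{0<|z|\le1\}$. Put $r=-\log|z|$ on the ends and $r=0$ elsewhere, and let $C_R=\{r\le R\}$. The constants implicit in $\lesssim$ depend only on these data.

For a tame harmonic bundle, let $\Lambda$ be the supremum over $C$ of the spectral radius of $\theta$. Let $b$ be the largest modulus of a residue of an eigenvalue of $\theta$, or $0$ if there is no puncture. On an end, the Schwarz lemma applied to the characteristic polynomial shows that the eigenvalues are $\lesssim b+\Lambda e^{-r/n}$. Theorem \ref{t:sim}(iii), applied on discs of radius $r/2$ in the universal cover of the end, gives
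\begin{equation}\label{e:main}
|\Psi|\lesssim b+\Lambda e^{-r/2n}+(1+r)^{-1}\qquad\text{on }C.
\end{equation}
The characteristic polynomials of $\theta$ lie in a fixed finite-dimensional space. By homogeneity,
\begin{equation}\label{e:hom}
\Lambda\lesssim\max_{1\le m\le n}\Bigl(\int_{C_0}|\tr\theta^m|\Bigr)^{1/m},\qquad \Lambda^2\lesssim\int_{C_0}|\Psi|^2 .
\end{equation}
Let $h_0$ be another metric on $(V,D)$, with self-adjoint part $\Psi_0$. The energy is convex along the geodesic from $h$ to $h_0$, and its first variation at $h$ is a boundary term. Hence
\begin{equation}\label{e:conv}
\int_{C_R}|\Psi|^2\le\int_{C_R}|\Psi_0|^2+c\int_{\partial C_R}d(h,h_0)\,|\Psi| .
\end{equation}

\begin{lemma}\label{l:apriori}
On a family of tame harmonic bundles, $\Lambda$ is bounded if and only if both $b$ and the class of the monodromy in $M(C)$ are bounded.
\end{lemma}

\begin{proof}
If $\Lambda$ is bounded, then so are $b$ and $|\Psi|$, and hence so is the monodromy in an orthonormal frame.

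For the converse we may assume that $C$ is connected, and we let constants depend on the given bounds. Let $\rho$ be the monodromy in an orthonormal frame at a base point. Let $|\gamma|$ be the word length for a finite symmetric generating set. By \eqref{e:main}, the generators have norm at most $e^{c(1+\Lambda)}$.

The equivariant polynomial maps from tuples of matrices to matrices form a finite module over the invariants \cite{Pro76}. Choose module generators $m_1=1,m_2,\dots,m_q$. For a generator $\gamma$, the matrix $\rho(\gamma)m_i(\rho)$ is a combination of the $m_j(\rho)$ whose coefficients are invariants, hence bounded. It follows that $\|\rho(\gamma)\|\le c^{|\gamma|}e^{c(1+\Lambda)}$ for all $\gamma$.

For a small fixed $\delta>0$, consider the Hermitian form $\sum_\gamma\delta^{|\gamma|}|\rho(\gamma)v|^2$. It lies at distance at most $c(1+\Lambda)$ from $h$, and the generators have norm at most $\delta^{-1/2}$ for it. Average its translates with a fixed equivariant partition of unity on the universal cover. This gives a metric $h_0$ with
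\[
|\Psi_0|\le c_R,\qquad d(h,h_0)\le c\Lambda+c_R\qquad\text{on }C_R .
\]
Here $c$ is independent of $R$, because the coefficient of $\Lambda$ in \eqref{e:main} is integrable in $r$. Now \eqref{e:main}--\eqref{e:conv} give
\[
\Lambda^2\le c_R+c(\Lambda+c_R)(1+\Lambda e^{-R/2n}).
\]
Fixing $R$ with $ce^{-R/2n}<1/2$ bounds $\Lambda$.
\end{proof}

\subsection{Invariant subvarieties}
Let $\cM=\cM(C)$ be the variety of points of $M(C)$ together with an ordering of the local monodromy eigenvalues at each puncture. It is finite over $M(C)$, and the eigenvalues give a morphism $\lambda:\cM\to T$ to a torus. We write points of $T$ as $ue^\ell$ with $|u_j|=1$ and $\ell$ real, and call a point \emph{unitary} if $\ell=0$.

Each $x\in\cM$ has a pure imaginary harmonic bundle $(V,D,h)$. For real $s$, let $\Phi_s(x)$ be the class of $(V,D_s)$. By Theorem \ref{t:sim}(ii), this defines maps $\Phi_s$ of $M(C)$ and of $\cM$, compatible with the map $\Phi_s(ue^\ell)=ue^{\ell\cos s}$ of $T$. Each path $s\mapsto\Phi_s(x)$ extends holomorphically to $s\in\C$.

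We say that $x$ has \emph{finite energy} if $\lambda(x)$ is unitary, that is, if $b=0$. We write $S^\fe$ for the set of such points in $S\subset\cM$, and put $E(x)=\int_C|\Psi|^2$ for $x\in\cM^\fe$. Note that $\Phi_{\pi/2}(\cM)\subset\cM^\fe$. On $\cM^\fe$ all the $(V,D_s,h)$ are pure imaginary, so there $\Phi$ is a group action.

\begin{lemma}\label{l:phi}
\begin{enumerate}
\item[(i)] If $x_\nu\to x$, then a subsequence of the harmonic bundles converges, up to isomorphism and smoothly on compact sets, to that of $x$. In particular $\Phi:\R\times\cM\to\cM$ is continuous.
\item[(ii)] The function $E$ is continuous and proper on $\cM^\fe$, and $\Lambda^2\lesssim E\lesssim1+\Lambda^2$.
\item[(iii)] For $|s|<\pi/2$, the map $\Phi_s$ is injective and properly homotopic to the identity through the maps $\Phi_{s'}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma \ref{l:apriori} and \eqref{e:main}, the equivariant harmonic maps are uniformly Lipschitz. After normalizing them at a base point, a subsequence converges smoothly on compact sets. The characteristic polynomials of the Higgs fields converge in their finite-dimensional space, so the limit is tame and pure imaginary. Its monodromy is therefore semisimple, and it has class $x$.

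(ii) Use \eqref{e:main} with $b=0$, dominated convergence, \eqref{e:hom} and Lemma \ref{l:apriori}.

(iii) Suppose that $\Phi_{s_\nu}(x_\nu)$ is bounded and $|s_\nu|\le|s|$. Then $b(x_\nu)\cos s_\nu$ is bounded. Rotation changes neither $\Lambda$ nor $b$, so two applications of Lemma \ref{l:apriori} show that $x_\nu$ is bounded. This proves properness.

By Theorem \ref{t:sim}(ii), the filtration of $(V,D_s,h)$ at a puncture gives the generalized $\mu$-eigenspace the weight $\kappa\tan s\log|\mu|$. It is thus determined by the monodromy. On any local subsystem the determinants of the local monodromies have product $1$, so every local subsystem has degree zero. The stable summands are therefore irreducible, and $(V,D_s)$ is semisimple. Hence $\Phi_s(x)$ determines the filtered local system. By Theorem \ref{t:sim}(i) it determines $(V,D_s,h)$, and so it determines $x$.
\end{proof}

A Zariski closed subset $S$ of $\cM$ or $M(C)$ is \emph{invariant} if $\Phi_s(S)\subset S$ for all real $s$. By analyticity and continuity, it suffices to check that $\Phi_s(x)\in S$ for $x$ in a dense subset of $S$ and for $|s|$ small depending on $x$. In particular, the irreducible components of an invariant set are invariant.

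In the next lemma, part (i) follows an argument of Arapura \cite{Ara92}. Part (ii) takes the place of the density of quasi-unipotent points in \cite{EK23,BBT24}.

\begin{lemma}\label{l:inv}
Let $S\subset\cM$ be irreducible and invariant, and let $Q=\overline{\lambda(S)}$.
\begin{enumerate}
\item[(i)] $Q$ is a unitary translate of a subtorus $T_S\subset T$.
\item[(ii)] If $U\subset S$ is Zariski open and non-empty, then $U^\fe$ is non-empty and dense in $S^\fe$.
\item[(iii)] $\Phi_s(S)=S$ for $|s|<\pi/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The set $Q$ is stable under all $\Phi_s$. So if $t=ue^\ell\in Q$, then $tT_\ell\subset Q$, where the subtorus $T_\ell$ is the Zariski closure of $e^{\R\ell}$. The closed sets $\{t=ue^\ell\in Q: e^\ell\in T_1,\ tT_1\subset Q\}$, for $T_1$ a subtorus, are countable in number and cover $Q$. By Baire's theorem one of them has interior. Then $Q$ is $T_1$-stable, and $Q\to T/T_1$ takes unitary values on an open set. This map is therefore constant.

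(ii) The map $\Phi_{\pi/2}$ projects $Q$ onto its unitary part, which is a connected real-analytic manifold, Zariski dense in $Q$. Hence, for every non-empty Zariski open $Q^\circ\subset Q$,
\begin{equation}\label{e:dense}
\{t\in Q:\Phi_{\pi/2}(t)\in Q^\circ\}\ \text{ is open and dense in }Q .
\end{equation}
Choose $Q^\circ$ so that $U$ is dense in each fibre of $\lambda|_S$ over $Q^\circ$. Since $\lambda|_S$ is open on a dense subset, the preimage $W\subset S$ of the set \eqref{e:dense} is dense. Moreover $\Phi_{\pi/2}(W)$ lies in the closure of $U^\fe$. It remains to note that $\Phi_{\pi/2}(S)=S^\fe$, because $\Phi$ is a group action on $S^\fe$.

(iii) By Lemma \ref{l:phi}(iii), the proper map $\Phi_s|_S$ fixes the fundamental class of $S$ in Borel--Moore homology. Its image is closed and cannot miss a non-empty open set.
\end{proof}

Call $S\subset\cM(C)$ \emph{simple} if it is irreducible and invariant, and its general point is an irreducible local system on each component of $C$.

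\begin{lemma}\label{l:simple}
Let $S_1\subset M(C_1)$ be irreducible and invariant. There is a disjoint union $C$ of copies of components of $C_1$, and a simple $S\subset\cM(C)$, such that the finite direct sum map $\cM(C)\to M(C_1)$ sends $S$ onto $S_1$.
\end{lemma}

\begin{proof}
There are finitely many types of decomposition into irreducible summands, so one type occurs on a dense Zariski open subset of $S_1$. The corresponding direct sum map commutes with $\Phi_s$, so the preimage of $S_1$ is invariant. Take a component of this preimage that dominates $S_1$ and meets the irreducible locus.
\end{proof}

\subsection{A spectral gap}
From now on $C=C'\sqcup C''$, the variety $S\subset\cM(C)$ is simple, and $p:S\to\cM(C'')$ is the projection. Let $S^\circ\subset S$ be a smooth dense Zariski open set on which the following hold:
\begin{itemize}
\item the local systems are irreducible on each component of $C$;
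\item the map to $M(C)$ is an immersion;
\item $\lambda$ has constant rank;
\item the centralizers of the local monodromies have constant dimension.
\end{itemize}
Put $H=\ker d\lambda\subset TS^\circ$, so that $H_x\subset H^1(C,\End V)$. We call the connected components of the fibres of $\lambda|_{S^\circ}$ \emph{leaves}.

Along a leaf the local monodromies stay in fixed conjugacy classes. A small holomorphic disc $\zeta\mapsto x_\zeta$ in a leaf is therefore represented by flat connections
\begin{equation}\label{e:disc}
D+\alpha_\zeta,\qquad \alpha_\zeta=\zeta\alpha+O(\zeta^2),
\end{equation}
with $\alpha_\zeta$ holomorphic in $\zeta$ and supported in $\{r\le 1\}$. In particular each $v\in H_x$ has a compactly supported representative $\alpha$. If $\alpha'$ is any closed representative of $w\in H_x$, put
\[
\omega(v,w)=\int_C\tr(\alpha\wedge\alpha'),\qquad\omega''(v,w)=\int_{C''}\tr(\alpha\wedge\alpha').
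\]
These are Goldman's forms \cite{Gol84}. They are holomorphic on $H$ over all of $S^\circ$. Indeed, $H^1_c(C,\End V)\to H^1(C,\End V)$ is a map of holomorphic bundles of constant rank there, and the cup product is holomorphic.

Define the vector field
\[
\eta(x)=\frac{d}{ds}\Big|_{s=0}\Phi_s(x)=[*\Psi].
\]
It is continuous by Lemma \ref{l:phi}(i). It is a section of $H$, since $S$ is invariant and $\cos'(0)=0$.

Let $D^*$ be the formal adjoint of $D$ on $\End V$, and put $L=D^*D$. Write $\beta^\herm=(\beta+\beta^\dagger)/2$. In an orthonormal frame of $TC$, the equation $\nabla{*\Psi}=0$ gives
\[
D^*\beta=\sum_i\bigl(-\nabla_i\beta_i+[\Psi_i,\beta_i]\bigr),\qquad L=\nabla^*\nabla+\sum_i(\operatorname{ad}\Psi_i)^2,\qquad {*D}(*\beta^\dagger)=-(D^*\beta)^\dagger .
\]
So $L$ commutes with $\dagger$. When $D$ varies by $\beta$ and $h$ is fixed, the variation of $*\nabla{*\Psi}$ is $-(D^*\beta)^\herm$.

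Cut-off functions $\chi(r/R)$ have differentials tending to $0$ in $L^2$. Integration by parts then gives the following.
\begin{quote}
$(\ast)$ If $\tau$ is bounded and $L\tau$ has compact support, then $D\tau$ is square integrable, and $\int\tr(D\tau\wedge\gamma)=0$ for every closed square integrable form $\gamma$. If $L\tau=0$, then $D\tau=0$.
\end{quote}

\begin{proposition}\label{p:hodge}
Let $x\in S^\circ$. There is a linear map $v\mapsto\beta_v$ from $H_x$ to square integrable forms with the following properties.
\begin{enumerate}
\item[(i)] $D^*\beta_v=0$, and $\beta_v=\alpha-D\tau$ with $\alpha$ a compactly supported representative of $v$ and $\tau$ bounded.
\item[(ii)] The class $Jv=[*\beta_v^\dagger]$ lies in $H_x$, and
\[
\omega(v,Jw)=g(v,w):=\langle\beta_v,\beta_w\rangle_{L^2(C)},\qquad \omega''(v,Jw)=g''(v,w):=\langle\beta_v,\beta_w\rangle_{L^2(C'')}.
\]
In particular $J$ is an antilinear bijection of $H_x$.
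\item[(iii)] Along any holomorphic disc in the leaf with tangent vector $v$ at $\zeta=0$, both $\eta$ and $\tr\theta^m$ have partial derivatives at $0$, and
\[
\frac{\partial\eta}{\partial\bar\zeta}=\frac12Jv,\qquad \frac{\partial\tr\theta^m}{\partial\operatorname{Re}\zeta}=m\tr\bigl(\theta^{m-1}(\beta_v^\herm)^{1,0}\bigr).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: differentiating the metric.} Take a disc as in \eqref{e:disc}, and work on one component of $C$. For real $\epsilon$, write the pure imaginary metric of $D+\alpha_\epsilon$ as $h_\epsilon=h(e^{\sigma_\epsilon}\cdot,e^{\sigma_\epsilon}\cdot)$. Here $\sigma_\epsilon$ is self-adjoint, and we normalize it to be traceless at a base point. The projective linear group acts properly on irreducible representations. So Lemma \ref{l:phi}(i) and uniqueness show that $\sigma_\epsilon\to0$ smoothly on compact sets.

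Where $r\ge1$, the metrics $h$ and $h_\epsilon$ are harmonic for the same connection. Their distance, which is a multiple of $|\sigma_\epsilon|$, is then subharmonic. It is $o(r)$ by Theorem \ref{t:sim}(ii). Hence $m_\epsilon=\sup|\sigma_\epsilon|$ is finite and is attained in $\{r\le1\}$.

The connection $e^{\sigma_\epsilon}(D+\alpha_\epsilon)e^{-\sigma_\epsilon}$ has harmonic metric $h$. This equation can be written as a linear elliptic system $L_\epsilon\sigma_\epsilon=\epsilon f_\epsilon$, where $L_\epsilon\to L$ and $f_\epsilon\to(D^*\alpha)^\herm$ smoothly on compact sets. By interior estimates, $\sigma_\epsilon/(m_\epsilon+|\epsilon|)$ is precompact in $C^\infty_{\rm loc}$.

Suppose that $\epsilon/m_\epsilon\to0$ along a sequence. A limit of $\sigma_\epsilon/m_\epsilon$ is then a non-zero bounded solution of $L\sigma=0$. By $(\ast)$ it is flat, hence scalar, which contradicts the normalization. So $m_\epsilon=O(\epsilon)$. Every limit of $\sigma_\epsilon/\epsilon$ is a bounded normalized solution of $L\sigma=(D^*\alpha)^\herm$. Such a solution is unique by $(\ast)$, so $\sigma_\epsilon/\epsilon\to\sigma$.

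Along the imaginary axis we obtain in the same way a bounded self-adjoint $\sigma'$ with $L\sigma'=(iD^*\alpha)^\herm$. Put $\tau=\sigma-i\sigma'$ and $\beta=\alpha-D\tau$. Then $D^*\beta=0$, and $\beta$ is square integrable by $(\ast)$. Conjugate further by the unitary transformations $e^{-i\epsilon\sigma'}$ on the real axis and $e^{i\epsilon\sigma}$ on the imaginary axis. The points $x_\epsilon$ and $x_{i\epsilon}$ are then represented by connections with harmonic metric $h$ of the form
\begin{equation}\label{e:exp}
D+\epsilon\beta+o(\epsilon),\qquad D+i\epsilon\beta+o(\epsilon)\qquad\text{in }C^\infty_{\rm loc}.
\end{equation}
This gives the formula for $\tr\theta^m$, with $\beta$ in place of $\beta_v$.

\emph{Step 2: differentiating $\eta$.} Let $\chi$ be the trace of the holonomy along a loop, regarded as a holomorphic function of the connection. Such functions embed $M(C)$ in an affine space, and $\eta\chi=d\chi_D(*\Psi)$. When $D$ varies by $\beta$, this expression varies by
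\[
d^2\chi_D(\beta,*\Psi)+\tfrac12\,d\chi_D(*\beta)+\tfrac12\,d\chi_D(*\beta^\dagger).
\]
The first two terms are complex linear in $\beta$, and the last is antilinear. So \eqref{e:exp} gives $\partial\eta/\partial\bar\zeta=\frac12[*\beta^\dagger]$. Since $\eta$ is a section of the holomorphic bundle $H$, it follows that $[*\beta^\dagger]\in H_x$.

\emph{Step 3: linearity.} Let $\mathcal H$ be the complex vector space spanned by the forms $\beta$ obtained from all discs. For $\beta=\alpha-D\tau$ and $\beta'$ in $\mathcal H$, property $(\ast)$ gives
\[
\omega([\beta],[*\beta'^\dagger])=\langle\alpha,\beta'\rangle=\langle\beta,\beta'\rangle,
\]
and likewise on $C''$. Hence $\mathcal H\to H_x$ is injective. It is surjective by Step 1, and we let $v\mapsto\beta_v$ be its inverse.
\end{proof}

Put $\pi=(p,\lambda):S\to\cM(C'')\times T$, and let $d$ be the dimension of its general fibre.

\begin{proposition}\label{p:gap}
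The map $\pi$ has constant rank on $S^\circ$. There is $a>0$ such that, for all $x\in S^\circ$, we have $g''(v,v)\ge a\,g(v,v)$ whenever $v\in H_x$ is $g$-orthogonal to $\ker d\pi_x$. Moreover $\ker d\pi_x$ is the kernel of $g''$.
\end{proposition}

\begin{proof}
By Proposition \ref{p:hodge}(ii), $\omega$ is non-degenerate. So $\omega''(v,w)=\omega(Av,w)$ for a holomorphic endomorphism $A$ of $H$, and then $g''(v,w)=g(Av,w)$. Thus $A$ is self-adjoint and non-negative at each point. The coefficients of its characteristic polynomial are holomorphic and real on the connected manifold $S^\circ$, so they are constant.

If $Av=0$, then $\beta_v$ vanishes on $C''$, so $dp(v)=0$. Conversely, if $v\in H_x$ and $dp(v)=0$, then $\omega''(v,\cdot)=0$. Hence $\ker A=\ker d\pi$. Take for $a$ the least positive eigenvalue of $A$, or $a=1$ if $A=0$.
\end{proof}

\subsection{Comparison of energies}
Let $E''$ be the energy on $C''$, and put $\xi=J^{-1}\eta$.

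\begin{lemma}\label{l:energy}
Let $x\in(S^\circ)^\fe$.
\begin{enumerate}
\item[(i)] On a holomorphic disc in the leaf with tangent vector $v$ at $x$, the function $E$ is of class $C^1$ and has second derivatives at $0$ along both axes. At $0$ we have $\partial_\zeta E=g(v,\xi)$ and $\frac14\Delta E=\frac12g(v,v)$. The same holds for $E''$ and $g''$.
\item[(ii)] $g''(\xi,\xi)\le E''(x)$.
\item[(iii)] $E(x)\lesssim1+g(\xi,\xi)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) As in Step 1 above, $h$ is at bounded distance from the pure imaginary metric of $D+\alpha_\zeta$. Let $R\to\infty$ in \eqref{e:conv}, using \eqref{e:main} with $b=0$. This gives
\[
E(x_\zeta)\le\|\Psi+\alpha_\zeta^\herm\|^2=E(x)+2\operatorname{Re}\bigl(\zeta\,\omega(v,\eta)\bigr)+O(|\zeta|^2).
\]
The same bound holds around every point of the disc, and both $E$ and $\eta$ are continuous. Integrating it along segments in both directions shows that $E$ is $C^1$, with $\partial_\zeta E=\omega(\partial_\zeta x_\zeta,\eta)$. Now apply $\partial/\partial\bar\zeta$ and use Proposition \ref{p:hodge}. The argument works on each component of $C$ separately.

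(ii) The form $*\Psi$ is closed and square integrable. By $(\ast)$,
\[
g''(\xi,\xi)=\omega''(\xi,\eta)=\int_{C''}\tr(\beta_\xi\wedge*\Psi)\le g''(\xi,\xi)^{1/2}E''(x)^{1/2}.
\]

(iii) The path $\Phi_s(x)$ extends to a holomorphic disc in the leaf, with tangent vector $\eta$. For real $s$ it multiplies $\tr\theta^m$ by $e^{-ims}$. Proposition \ref{p:hodge}(iii) and \eqref{e:main} therefore give $|\tr\theta^m|\lesssim(1+\Lambda)^{m-1}|\beta_\eta|$. By \eqref{e:hom} we get $\Lambda\lesssim1+\|\beta_\eta\|$, and so $E\lesssim1+g(\eta,\eta)$.

It remains to prove that $\beta_\eta=*\beta_\xi^\dagger$, for then $g(\eta,\eta)=g(\xi,\xi)$. The difference of these forms is $D\sigma$ for some $\sigma$ with $L\sigma=0$ and $D\sigma$ square integrable. On an end, let $F(r)$, $P(r)$ and $\delta(r)^2$ be the integrals of $|\sigma|^2$, $|\nabla\sigma|^2$ and $|D\sigma|^2$ over the circle of level $r$. It suffices to show that $F$ is bounded, since the cut-off argument of $(\ast)$ then gives $D\sigma=0$.

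From $L\sigma=0$ we get
\[
\frac{d^2F}{dr^2}=2P+2\int|D\sigma-\nabla\sigma|^2,\qquad \Bigl(\frac{dF}{dr}\Bigr)^2\le4FP .
\]
Hence $\sqrt F$ is convex. If $F$ is unbounded, then $F\ge cr^2$ for large $r$. By \eqref{e:main},
\[
\frac{d\sqrt F}{dr}\le\sqrt P\le\delta+\frac{c\sqrt F}{1+r},
\]
so $F$ grows at most polynomially. Choose $0<\epsilon<1/2$ with $F^\epsilon=o(r)$. Since $|D\sigma-\nabla\sigma|^2\ge(1-2\epsilon)|\nabla\sigma|^2-c|D\sigma|^2$, we have for large $r$
\[
\frac{d^2F^\epsilon}{dr^2}\ge-cF^{\epsilon-1}\delta^2\ge-c\,r^{2\epsilon-2}\delta^2 .
\]
Now $\liminf dF^\epsilon/dr\le0$ and $\delta^2$ is integrable. Integrating from $r$ to $\infty$ gives $dF^\epsilon/dr\le c\,r^{2\epsilon-2}$. The right side is integrable, so $F$ is bounded, a contradiction.
\end{proof}

\begin{proposition}\label{p:lift}
There is a constant $c$ such that for every $x\in(S^\circ)^\fe$ some $x'\in S^\fe$ satisfies
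\[
p(x')=p(x),\qquad E(x')\le c\bigl(1+E''(x)\bigr).
\]
If $d=0$, one can take $x'=x$.
\end{proposition}

\begin{proof}
Let $F$ be the irreducible component through $x$ of the fibre of $\pi$. Let $\varphi$ be a regular function that vanishes on $S\setminus S^\circ$ but not at $x$. The set $\{y\in F:E(y)\le\min_FE+1\}$ is compact. For small $\epsilon>0$, the function $e^{-E}+\epsilon\log|\varphi|$ attains its maximum on this set at a point $x'$ with $\varphi(x')\neq0$ and $E(x')<\min_FE+1$.

Near $x'$ the variety $F$ is smooth, with tangent space $\ker d\pi$, and $\log|\varphi|$ is pluriharmonic. So $\Delta e^{-E}\le0$ at $x'$ on every holomorphic disc in $F$. By Lemma \ref{l:energy}(i), this says that
\[
|g(v,\xi)|^2\le\tfrac12\,g(v,v)\qquad\text{for all }v\in\ker d\pi_{x'} .
\]
The component of $\xi(x')$ in $\ker d\pi$ thus has squared norm at most $1/2$. By Proposition \ref{p:gap} and Lemma \ref{l:energy}(ii), the orthogonal component has squared norm at most $E''(x)/a$. Now apply Lemma \ref{l:energy}(iii). If $d=0$, then $F=\{x\}$.
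\end{proof}

\subsection{Dimension of the fibres}
We write $Q=\overline{\lambda(S)}$, $S_t=S\cap\lambda^{-1}(t)$ and $d_1=\dim S-\dim Q$.

For $|s|<\pi/2$, the map $\Phi_s$ is a continuous injection that takes fibres of $\lambda$ into fibres of $\lambda$, and likewise for $\pi$. By invariance of domain, it cannot lower the local dimension of a fibre. The Zariski closed locus where that dimension exceeds the generic value is therefore invariant. If this locus is non-empty, it contains a point of finite energy. So in the next two lemmas we need only consider fibres over unitary points $t_0\in Q$.

\begin{lemma}\label{l:eqlambda}
Every non-empty $S_t$ has pure dimension $d_1$.
\end{lemma}

\begin{proof}
Suppose that $t_0$ is unitary and that $F$ is a component of $S_{t_0}$ with $\dim F>d_1$. Then $F$ is invariant.

By flattening \cite{RG71}, there is a proper birational map $\tilde Q\to Q$ such that the strict transform $\tilde S\subset S\times\tilde Q$ is flat over $\tilde Q$. Let $Q^\circ$ be a dense Zariski open set over which $\tilde Q\to Q$ is an isomorphism. The fibres $G_q\subset S$ of $\tilde S\to\tilde Q$ are empty or of pure dimension $d_1$, and they cover $S$.

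We claim that $G_q$ is invariant when $q$ lies over $t_0$. By \eqref{e:dense}, there are $t_\nu\in Q^\circ$ tending to $q$ such that $t'_\nu=\Phi_{\pi/2}(t_\nu)\in Q^\circ$. We may assume that $t'_\nu$ tends to some $q'\in\tilde Q$. Flat maps are open, so each $x\in G_q$ is a limit of points $x_\nu\in S_{t_\nu}$. The points $\Phi_{s-\pi/2}\Phi_{\pi/2}(x_\nu)$ lie in $S_{t'_\nu}$ and tend to $\Phi_s(x)$. Hence $\Phi_s(G_q)\subset G_{q'}$ for all $s$. Taking $s=0$ shows that $G_q$ is a union of components of $G_{q'}$. So $\Phi_s(x)\in G_q$ for general $x\in G_q$ and small $s$, and the claim follows.

Let $\tilde F$ be the reduced preimage of $F$ in $\tilde S$. Take a general point of a component of $\tilde F$ that dominates $F$. Near this point $\tilde F$ is smooth, $\tilde F\to F$ is a submersion, and $\tilde F\to\tilde Q$ has constant rank. Choose a local holomorphic section $x\mapsto(x,q(x))$ of $\tilde F\to F$. The tangent spaces $T_x(F\cap G_{q(x)})$ form a holomorphic subbundle of $TF$ of rank at most $d_1$, over an open subset of $F$. By the claim, this subbundle contains $\eta$. It therefore contains all the derivatives $\partial\eta/\partial\bar\zeta$.

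Now $F$ embeds in $M(C)$, and by Lemma \ref{l:simple} it has a finite cover which is simple. The cover is generically \'etale and $\lambda$ is constant on it, so its bundle $H$ is the whole tangent bundle. By Proposition \ref{p:hodge}, the derivatives $\partial\eta/\partial\bar\zeta=\frac12Jv$ fill up $T_xF$ at a general point $x$. This contradicts $\dim F>d_1$.
\end{proof}

\begin{lemma}\label{l:eqpi}
Every non-empty fibre of $\pi$ has pure dimension $d$.
\end{lemma}

\begin{proof}
Suppose that $t_0$ is unitary and that some fibre of $\pi$ in $S_{t_0}$ contains an irreducible closed subvariety $\Sigma$ of dimension $d+1$. Put $k=d_1-d-1$. By Lemma \ref{l:eqlambda}, there is a morphism $w:S\to\C^k$ vanishing on $\Sigma$ such that $G=S_{t_0}\cap w^{-1}(0)$ has pure dimension $d+1$.

The target of $(\lambda,w):S\to Q\times\C^k$ is smooth, of dimension $\dim S-d-1$. By Remmert's open mapping theorem, this map is open at the points of $G$. Unitary points are Zariski dense in $Q$. So we can choose $(t_\nu,w_\nu)\to(t_0,0)$, with $t_\nu$ unitary, such that the fibre $G_\nu$ over $(t_\nu,w_\nu)$ meets $S^\circ$ in a dense smooth subset of dimension $d+1$.

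Let $\varphi$ be a regular function that vanishes on the components of $G$ other than $\Sigma$, and is non-zero at some $x\in\Sigma$. Put $R=E(x)+1$, and consider the upper semicontinuous function
\[
\Theta=E''-\tfrac a2E+\epsilon\log|\varphi|\qquad\text{on }S^\fe .
\]
Since $E''$ is constant on $\Sigma$, for small $\epsilon>0$ we have $\Theta(x)>\sup_{G\cap\{E=R\}}\Theta$. By openness there are $x_\nu\in G_\nu\cap S^\circ$ tending to $x$. The set $\{E=R\}$ is compact, so for large $\nu$,
\[
E(x_\nu)<R,\qquad\Theta(x_\nu)>\sup_{G_\nu\cap\{E=R\}}\Theta .
\]
Fix such a $\nu$, and a regular function $\varphi'$ that vanishes on $S\setminus S^\circ$ but not at $x_\nu$. For small $\epsilon'>0$, the function $\Theta+\epsilon'\log|\varphi'|$ has a local maximum on $G_\nu$ at a point where $\varphi\varphi'\ne0$.

By Lemma \ref{l:energy}(i), we have $g''\le\frac a2g$ on the tangent space of $G_\nu$ at that point. This space has dimension $d+1$, so it contains a non-zero vector orthogonal to $\ker d\pi$. This contradicts Proposition \ref{p:gap}.
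\end{proof}

\subsection{End of the proof}

\begin{theorem}\label{t:curves}
Let $S\subset\cM(C'\sqcup C'')$ be simple, and let $p:S\to\cM(C'')$ be the projection. Then $p(S)$ is Zariski closed, and all non-empty fibres of $p$ have the same pure dimension. If this dimension is zero, then $p$ is finite.
\end{theorem}

\begin{proof}
\emph{The image is closed.} The variety $P=\overline{p(S)}$ is invariant. We first show that $P^\fe\subset p(S)$. Let $y\in P^\fe$, and write $\Phi_{-\pi/2}(y)=\lim p(x_\nu)$. The points $\Phi_{\pi/2}(x_\nu)$ have finite energy, and their images tend to $y$. By Lemma \ref{l:inv}(ii), $y$ is then a limit of images of points of $(S^\circ)^\fe$. By Proposition \ref{p:lift} and Lemma \ref{l:phi}(ii), $y$ is a limit of images of a bounded sequence in $S$. Hence $y\in p(S)$.

Now consider the constructible set $B=P\setminus p(S)$. For $|s|<\pi/2$, the map $\Phi_s$ is injective on $P$ and surjective on $S$, so $\Phi_s(B)\subset B$. Thus the components of $\overline B$ are invariant. If $B$ were non-empty, Lemma \ref{l:inv}(ii) would give a point of finite energy in $B$. We have just excluded this.

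\emph{The fibres are equidimensional.} Let $K$ be the identity component of the kernel of the projection of $T_S$ to the eigenvalue torus of $C''$. The map $\lambda$ sends each fibre of $p$ into finitely many cosets of $K$. By Lemma \ref{l:eqpi}, every fibre of $p$ has dimension at most $d+\dim K$.

Fix a real $\ell$ such that $e^{\R\ell}$ is a Zariski dense subgroup of $K$. The points $x\in S$ with $\lambda(x)=ue^\ell$ for some unitary $u$ are Zariski dense in $S$. For such an $x$, the point $p(x)$ has finite energy. So the points $\Phi_{-s}\Phi_s(x)$ all lie in the fibre of $p$ through $x$. Their images $ue^{\ell\cos^2s}$ under $\lambda$ are Zariski dense in $uK$, so this fibre has dimension $d+\dim K$. This is therefore the dimension of the general fibre. No component of a fibre has smaller dimension than the general fibre, so all non-empty fibres have pure dimension $d+\dim K$.

\emph{Finiteness.} Suppose that $d=\dim K=0$. By Proposition \ref{p:lift}, Lemma \ref{l:inv}(ii) and continuity,
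\[
E\le c(1+E'')\qquad\text{on all of }S^\fe .
\]
Let $x_\nu\in S$ be such that $p(x_\nu)$ is bounded. Since $K$ is trivial, Lemma \ref{l:inv}(i) shows that $b(x_\nu)$ is bounded. The points $\Phi_{\pi/2}(x_\nu)$ have finite energy and bounded images under $p$, so they are bounded by the inequality above. Apply Lemma \ref{l:apriori} to the tame harmonic bundles $(V,D_{\pi/2},h)$ attached to the $x_\nu$. It shows that $\Lambda(x_\nu)$ is bounded. By the same lemma, $x_\nu$ is bounded. Hence $p$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By the Lefschetz theorem there are smooth connected curves $C_X\to X$ and $C_Y\to Y$ inducing surjections on fundamental groups. They give closed embeddings
\[
\MB(X,N)\subset M(C_X\sqcup C_Y),\qquad\MB(Y,N)\subset M(C_Y),
\]
under which $j_Y$ becomes the projection. By Theorem \ref{t:moc}, the harmonic bundle of a point of $\MB(X,N)$ is pulled back from $X$, and so are its connections $D_s$. Thus $\MB(X,N)$ is invariant, and so is its component $S$.

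By Lemma \ref{l:simple}, there is a finite surjection $S'\to S$ from a simple $S'\subset\cM(C'\sqcup C'')$. Here $C'$ consists of copies of $C_X$, and $C''$ of copies of $C_Y$. The composite $S'\to S\to M(C_Y)$ equals $p$ followed by the finite map $\cM(C'')\to M(C_Y)$. By Theorem \ref{t:curves}, this composite has closed image and equidimensional fibres, and it is finite if the fibres have dimension zero. These properties descend along $S'\to S$.
\end{proof}

\section{Proof of Theorems \ref{B} and \ref{C}}\label{s:BC}

\subsection{Finiteness over the integers}
Theorem \ref{t:red} concerns local fields only. The following form of the valuative criterion shows that they suffice.

\begin{lemma}\label{l:val}
Let $A\subset B$ be finitely generated rings and let $\phi\in B$. Suppose that every homomorphism from $B$ to a non-archimedean local field $K$ that sends $A$ into $\cO_K$ also sends $\phi$ into $\cO_K$. Then $\phi$ is integral over $A$.
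\end{lemma}

\begin{proof}
Integrality can be checked modulo each minimal prime, so we may assume that $B$ is a domain. Suppose that $\phi$ is not integral. Then $\phi^{-1}$ is not a unit of the subring $A'=A[\phi^{-1}]$ of $B[\phi^{-1}]$, so it lies in a maximal ideal $\mathfrak m$ of $A'$.

By Chevalley's theorem, the image of $\Spec B[\phi^{-1}]\to\Spec A'$ contains the set $\{a\ne0\}$ for some non-zero $a\in\mathfrak m$. Let $\mathfrak p\subset\mathfrak m$ be maximal among the primes in $\mathfrak m$ that do not contain $a$. The local domain $(A'/\mathfrak p)_{\mathfrak m}$ becomes a field on inverting $a$, so it has dimension one. Its fraction field is therefore a global field.

By the Nullstellensatz, the map from $A'$ to this field extends to a map from $B[\phi^{-1}]$ to a finite extension of it. Complete this extension at a place dominating $(A'/\mathfrak p)_{\mathfrak m}$. We get a local field in which $A$ is integral and $|\phi|>1$, a contradiction.
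\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Invariants commute with flat base change, so we may assume that $k$ is $\Z$ or $\F_p$. We apply Lemma \ref{l:val} with $B=\cO(R_{\rm B}(X,N)_k)$ and $A=j_Y^*\cO(\MB(Y,N)_k)$.

A homomorphism $B\to K$ sending $A$ into $\cO_K$ is a representation $\varrho:\pi_1(X)\to\GL_N(K)$ for which all eigenvalues of $f^*\varrho$ are integral. Over a finite extension of $K$, each absolutely irreducible factor of $f^*\varrho$ is bounded, by Burnside's theorem and the non-degeneracy of the trace form. Since $\pi_1(Y)$ is finitely generated, a diagonal conjugation then shows that $f^*\varrho$ is bounded.

The variety $Y$ dominates the normalization of $Z$, so the image of $\pi_1(Y)$ has finite index in the fundamental group of that normalization. By Theorem \ref{t:red}, $\varrho(\pi_1(Z))$ is bounded, and hence conjugate into $\GL_N(\cO_K)$. So every function in $j_Z^*\cO(\MB(Z,N)_k)$ takes an integral value at $\varrho$. By Lemma \ref{l:val}, these functions are integral over $A$. Since $j_Y$ factors through $j_Z$ and all the schemes are of finite type, $j_Y$ is finite if and only if $j_Z$ is.

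If the image of $\pi_1(Z)$ has finite index, then $\varrho$ itself is bounded. The same argument then applies to every function on $\MB(X,N)_k$.
\end{proof}

\subsection{A universal finite quotient}

\begin{proof}[Proof of Theorem \ref{C}]
The representations $\varrho$ with $f^*\varrho=1$ form a closed subscheme $\Spec A$ of $R_{\rm B}(X,N)_\Z$. Let $\Delta_N$ be the image of $\pi_1(Z)$ under the universal representation into $\GL_N(A)$. It has the required factorization property, and we must show that it is finite.

By primary decomposition, $A$ embeds in a finite product of Artinian local rings with finitely generated residue fields. Let $(A_1,\mathfrak m,K)$ be one of them. It suffices to show that $\pi_1(Z)$ has finite image in $\GL_N(A_1)$.

If $K$ has characteristic zero, then $A_1$ is a finite-dimensional algebra over a copy of $K$, and $K$ embeds in $\C$. So $\GL_N(A_1)$ embeds in some $\GL_m(\C)$, and Theorem \ref{t:sha} applies.

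If $K$ has characteristic $p$, then the image of $\pi_1(Z)$ in $\GL_N(K)$ is finite by Theorem \ref{t:sha}. The kernel of $\GL_N(A_1)\to\GL_N(K)$ is nilpotent of finite exponent, as the filtration by powers of $\mathfrak m$ shows. Its finitely generated subgroups are therefore finite. Since $\pi_1(Z)$ is finitely generated, its image in $\GL_N(A_1)$ is finite.
\end{proof}

\end{document}
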